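# Finite-time blow-up for the 2D FENE dumbbell model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the FENE dumbbell model, a viscous fluid is driven by the stress of finitely extensible polymers whose distribution obeys a Fokker–Planck equation. We prove that strong solutions of the incompressible model can blow up in finite time in the whole plane, without forcing, when the solvent viscosity is small and the extensibility is large. The initial datum has finite energy and is smooth away from one point. It lies in the critical Besov class $B^{1+2/p}_{p,1}\times B^{2/p}_{p,1}$, where the problem is locally well posed. The velocity gradient and the polymer stress grow like $(T-t)^{-1}$. The singularity is made of infinitely many nested layers. Across each layer the stretched polymers turn slightly, and the strain rate increases.

## 1. Introduction

The finitely extensible nonlinear elastic (FENE) dumbbell model is a basic kinetic model of dilute polymer solutions [3]. A molecule is represented by its end-to-end vector $R$, which is confined to the unit ball $B$. For an incompressible solvent the equations are
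$$
\begin{cases}
\partial_tu+u\cdot\nabla u-\mu\Delta u+\nabla\Pi=\operatorname{div}\tau,\qquad \operatorname{div}u=0,\\
\partial_t\psi+u\cdot\nabla\psi=\operatorname{div}_R\big(-\nabla u\,R\,\psi+\nabla_R\psi+\nabla_R\mathcal U\,\psi\big),\\
\tau=\tau[\psi]=\int_BR\otimes\nabla_R\mathcal U\,\psi\,dR,\qquad \mathcal U=-k\log(1-|R|^2),
\end{cases}\tag{1.1}
$$
with zero flux on $\partial B$. Here $u(t,x)$ is the velocity, $\Pi$ is the pressure, and $\psi(t,x,\cdot)$ is a probability density. The constant $\mu>0$ is the solvent viscosity, and $k>0$ measures the extensibility. The equilibrium is the probability density $\psi_\infty$ proportional to $(1-|R|^2)^k$. Throughout, $x\in\mathbb R^2$ and $B\subset\mathbb R^2$.

Local strong solutions of (1.1) and its variants were constructed by Renardy [16], Jourdain, Lelièvre and Le Bris [10], Zhang and Zhang [18], and Masmoudi [14]. For Besov spaces above the critical index, see [12]. Global strong solutions exist near equilibrium [14], and in two dimensions when the polymer distribution alone is sufficiently close to equilibrium [4]. Masmoudi [15] constructed global weak solutions for large data.

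Whether large strong solutions are global in two dimensions is a well-known open problem, see [15, 13]. The answer is yes for the co-rotational model, in which $\nabla u$ is replaced by its antisymmetric part [11, 14]. It is also yes for rod models with bounded stress [5]. These proofs use a priori bounds on the stress which are not available for (1.1).

The question also matters for compressible flows. Gao, Wu, Yao and Yu [9] derived the three-dimensional periodic version of (1.1) from the compressible FENE model in the limit of large volume viscosity, for data near equilibrium. For planar Newtonian fluids the same limit holds for large velocities [7], because the limit system is globally regular.

We show that (1.1) is not globally regular in critical spaces. To our knowledge, no finite-time singularity was previously known for this system.

### 1.1. Statement of results

Let $\mathcal L^2=L^2(B;dR/\psi_\infty)$. For $2<p<4$, let $\mathcal X_p$ be the set of pairs $(u,\psi)$ with $\operatorname{div}u=0$, $\psi\ge0$, $\int_B\psi\,dR=1$ and
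$$
u\in L^2\cap B^{1+2/p}_{p,1}(\mathbb R^2),\qquad \psi-\psi_\infty\in L^2\cap B^{2/p}_{p,1}(\mathbb R^2;\mathcal L^2).
$$
In this class $\nabla u$ and $\tau$ are bounded and continuous. We first record that it is a class of well-posedness.

**Theorem 1.1.** *Let $2<p<4$, $\mu>0$ and $k>1$. For each datum in $\mathcal X_p$, system (1.1) has a unique solution in $C([0,T_0];\mathcal X_p)$, where $T_0>0$ depends only on the parameters and on the norm of the datum.*

Our main result is that this solution need not be global.

**Theorem 1.2.** *Let $2<p<4$, $0<\mu\le\mu_0(p)$ and $k\ge k_0(p,\mu)$. There are $T>0$ and a solution $(u,\psi)\in C([0,T);\mathcal X_p)$ of (1.1) with the following properties.*

1. *The datum $(u_0,\psi_0)$ is $C^\infty$ in $x$ for $x\ne0$, and $\psi_0=\psi_\infty$ for large $|x|$.*
2. *There are $c,C>0$ such that, for $0\le t<T$,*
$$
\frac c{T-t}\le|\nabla u(t,0)|\le\|\nabla u(t)\|_{L^\infty}\le\frac C{T-t},\qquad \frac c{T-t}\le|\tau(t,0)|\le\frac C{T-t}.
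$$
3. *There are smooth solutions $(u_j,\psi_j)$ on $[0,T]$ whose data converge to $(u_0,\psi_0)$ in $\mathcal X_p$, and for which $\int_0^T|\tau[\psi_j](t,0)|\,dt\to\infty$.*

**Remark 1.3.** The velocity $u_0$ is $C^1$ with finite energy, so the Newtonian flow starting from it is smooth for all $t>0$. The singularity is caused by the polymers. By part 3, even for smooth solutions there is no a priori bound for $\tau$ in $L^1_tL^\infty_x$ that is uniform on compact subsets of $\mathcal X_p$.

**Remark 1.4.** In the units of (1.1), the polymers contribute a shear viscosity of about $1/(4k)$ near equilibrium, and an extensional viscosity of order one when fully stretched. Our parameters therefore describe a dilute solution of long molecules.

**Remark 1.5.** We prove no Hölder bound for $\nabla u_0$ or $\psi_0$ at the origin. Blow-up from Hölder or $C^\infty$ data is not settled here.

### 1.2. Main difficulties and strategies

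In a strong flow the dumbbells are fully stretched along a material direction $n$, and
$$
\tau\approx a\,n\otimes n,\qquad a=n\cdot\nabla u\,n,
$$
see [3]. Further stretching does not increase the stress, which is only as large as a viscous one. Growth must come from its anisotropy.

Consider a thin layer that makes an angle of about $1/m$ with $n$, and let $n$ turn by a small angle $q$ across it. If $1\ll m\ll\mu^{-1/2}$, the shear traction on the layer is about $a/m$. Its continuity forces $a$ to increase by $aw$, where $w=mq$. By incompressibility, this increment also equals $\partial_tw$. If $\zeta$ counts nested layers, we arrive at
$$
\partial_\zeta a=\partial_tw=aw,\qquad\text{with the solution}\qquad a=\frac1{T-t+e^{-\zeta}},\quad w=e^{-\zeta}a.\tag{1.2}
$$
The initial amplitudes are integrable in $\zeta$, while the innermost strain rate blows up.

Building singularities from nested layers is an idea of Córdoba, Martínez-Zoroa and Zheng [6]. System (1.2) is a continuous analogue of their ODE model, and is of the same type as Elgindi's fundamental model [8]. Localized plane waves over a smooth parent flow are used in recent constructions for the Euler equations [1, 19]. For (1.1) there are three further difficulties.

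First, stretching aligns the layers with $n$. A background shear is needed to hold them at an angle, and the layers themselves change this shear. We use two families of layers with opposite signs to keep it in a fixed range.

Second, the stress follows the strain rate with a delay of order $a^{-2}$. Oscillations on this time scale could be amplified by the infinitely many layers. We compute the response of the Fokker–Planck boundary layer and show that the bound $|\partial_ta|\lesssim a^{23/8}$ is preserved, up to a bounded error in $a$.

Third, the layers must be inserted into exact solutions. The critical norm is invariant under dilations, so each layer can be placed at an arbitrarily small scale. At that scale the previous flow is linear and inertia is negligible.

Section 2 contains the notation and the proof of Theorem 1.1. Section 3 treats the Fokker–Planck equation, and Section 4 the layers. Theorem 1.2 is proved in Section 5.

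## 2. Preliminaries

### 2.1. Notations

We write $(\nabla u)_{ij}=\partial_ju_i$ and $z^\perp=Jz$, where $J$ is the rotation by $\pi/2$. A dot denotes a time derivative, and the prefix $\delta$ a first variation. We put
$$
\varrho=\tfrac12(1-|R|^2),\qquad f=k/\varrho,\qquad N=\mu^{-1/4}.
$$
Then $\nabla_R\mathcal U=fR$, $\nabla_Rf=f^2R/k$ and $f|R|^2=f-2k$. The operator $\mathcal L\psi=\operatorname{div}_R(\psi_\infty\nabla_R(\psi/\psi_\infty))$ is self-adjoint on $\mathcal L^2$, and $-\mathcal L$ has the quadratic form $\|\psi\|^2_{\dot{\mathcal H}^1}=\int\psi_\infty|\nabla_R(\psi/\psi_\infty)|^2dR$.

The homogeneous critical norm is
$$
\|g\|_{\dot B}=\int_0^\infty r^{-2/p}\sup_{|z|\le r}\|g(\cdot+z)-g\|_{L^p}\frac{dr}r .
$$
It is invariant under dilations. It satisfies $\|g\|_{\dot B}+\|g\|_{L^\infty}\le C\|g\|_{\dot B^1_{2,1}}\le C\|g\|_{H^2}$, and $L^2\cap\dot B\subset B^{2/p}_{p,1}$. Moreover,
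$$
\|g\circ F\|_{\dot B}\le|F|^{2/p}\|g\|_{\dot B}\qquad\text{for matrices $F$ with }\det F=1.\tag{2.1}
$$

Constants are chosen in the following order. First come small absolute constants $\epsilon,s_0$ and a large absolute constant $\Lambda$. Then $N$ is large depending on $p$, next $k$ is large depending on $N$, and finally the initial strain rate $a_0$ is large. In Sections 3 and 4, the constants in $C$, $O(\cdot)$ and $\asymp$ may depend on $N$ and $k$, but not on $a_0$ or $T$. We write $o(1)$ for quantities that this order of choices makes uniformly as small as we wish.

### 2.2. Inequalities and local theory

**Lemma 2.1.** *For $k>1$, with $\operatorname{div}_R$ defined by duality,*
$$
|\tau[\psi]|\le C\|\psi\|_{\mathcal L^2},\qquad |\langle\operatorname{div}_RF,\phi\rangle_{\mathcal L^2}|\le\|F\|_{\mathcal L^2}\|\phi\|_{\dot{\mathcal H}^1},\qquad \|e^{t\mathcal L}\operatorname{div}_RF\|_{\mathcal L^2}\le t^{-1/2}\|F\|_{\mathcal L^2}.
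$$

*Proof.* The first two bounds follow from the Cauchy–Schwarz inequality and $\int f^2\psi_\infty<\infty$. The third follows from the second and the spectral theorem. ∎

By Duhamel's formula, the solution in $C_t\mathcal L^2$ of
$$
\partial_t\psi=\mathcal L\psi-\operatorname{div}_R(A(t)R\psi)\tag{2.2}
$$
depends smoothly on its datum and on the continuous matrix $A$. Equation (2.2) gives the law of the diffusion $dR=(AR-fR)dt+\sqrt2\,dW$, which stays in $B$ [10]. Its generator $\mathcal G$ satisfies
$$
\mathcal Gf^l=\frac lk f^{l+1}\Big(R\cdot AR+2-\Big(1-\frac{l+1}k\Big)f|R|^2\Big).\tag{2.3}
$$
For large $k$ we have $\dot\tau=\int\mathcal G(fR\otimes R)\psi\,dR$, and this is a bounded functional of $\psi\in\mathcal L^2$. Hence $\tau$ depends smoothly on the datum and on $A$ as an element of $C^1_t$.

*Proof of Theorem 1.1.* Let $r=2/p\in(\frac12,1)$ and $\varphi=\psi-\psi_\infty$. Let $\Phi_{t',t}$ be the flow of $u$ from time $t$ to time $t'$. Then
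$$
\varphi(t)=e^{t\mathcal L}\varphi_0\circ\Phi_{0,t}-\int_0^te^{(t-t')\mathcal L}\operatorname{div}_R\big(\nabla u\,R\,\psi\big)(t')\circ\Phi_{t',t}\,dt'.
$$
For measure-preserving $\Phi$, Vishik's estimate [17] states that
$$
\|\Delta_j(\Delta_{j'}g\circ\Phi)\|_{L^p}\le C2^{-|j-j'|}\max_\pm\|\nabla\Phi^{\pm1}\|_{L^\infty}\|\Delta_{j'}g\|_{L^p}.
$$
We combine it with Lemma 2.1 and the standard heat and product estimates [2]. In the Chemin–Lerner norms $\|\cdot\|_r$ of $\widetilde L^\infty(0,T_0;B^r_{p,1})$, with $T_0\le1$, this gives
$$
\|u\|_{r+1}\le C\big(\|u_0\|_{B^{r+1}_{p,1}}+\|\varphi\|_r+\sqrt{T_0}\,\|u\|_{r+1}^2\big),
$$
$$
\|\varphi\|_r\le Ce^{CT_0\|u\|_{r+1}}\big(\|\varphi_0\|_{B^r_{p,1}}+\sqrt{T_0}\,\|u\|_{r+1}(1+\|\varphi\|_r)\big).
$$
These bounds close for small $T_0$.

Since $2r>1$, multiplication maps $B^r_{p,1}\times B^{r-1}_{p,1}$ to $B^{r-1}_{p,1}$. Take two solutions with the same datum. Let $D_1$ be the distance between the velocities in $L^1_tB^r_{p,1}$, and $D_2$ the distance between the densities in $L^1_tB^{r-1}_{p,1}$. The same estimates give
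$$
D_1\le CD_2+C\sqrt{T_0}\,D_1,\qquad D_2\le C\sqrt{T_0}\,(D_1+D_2).
$$
This proves uniqueness, and also the convergence of the iteration that solves the two linear equations alternately. The Chemin–Lerner bounds give continuity in time, and the energy estimate propagates the $L^2$ norms. ∎

A solution is called *smooth* if $(u,\psi-\psi_\infty)\in C_t(H^j\times H^j(\mathcal L^2))$ for all $j$. Smooth solutions exist locally, and they continue as long as the $H^3$ norm is bounded. This is the local theory of [14] together with the usual tame energy estimates.

## 3. The stress at large strain rates

Let $a>0$ and $h$ be continuous on $[-1,t]$, where $t\le1$. Let $\Sigma$ be the stress of the solution of (2.2) with matrix
$$
\tilde A=\begin{pmatrix}a&h\\0&-a\end{pmatrix}
$$
and datum $\psi(-1)=\psi_\infty$. Let $\delta\Sigma$ be its variation in a continuous direction $(\delta a,\delta h)$. Put
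$$
\sigma(t')=\int_{-1}^{t'}a,\qquad\alpha=a(t),\qquad I=[t-\alpha^{-2+\epsilon},t].
$$
We assume that on $[-1,t]$
$$
|h|\le5Na,\qquad|\log a-\sigma|\le\epsilon^2\sigma+1,\tag{3.1}
$$
$$
|\delta a|+|\delta h|\le Ca\,e^{-(1-\epsilon)(\sigma(t)-\sigma)},\tag{3.2}
$$
and that there are continuous, piecewise $C^1$ functions $a^r,\delta a^r$ with
$$
|a-a^r|+|\delta a-\delta a^r|\le C,\qquad|\dot a^r|\le Ca^{23/8}.\tag{3.3}
$$
Let $P_\lambda$ be convolution in time with $\lambda e^{-\lambda t}\mathbf 1_{t>0}$. Convolutions are applied to restrictions to $I$, and their norm is the $L^1$ norm of the kernel.

**Proposition 3.1.** *There are two exponentially decaying kernels on $(0,\infty)$, depending only on $k$, with the following properties. Let $\mathcal K,\mathcal K'$ be the corresponding convolutions, rescaled to the time unit $\alpha^{-2}$, and let $P=P_{\alpha^2/k}$. Then $\mathcal K$ has mass one, and*
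$$
\|\mathcal K-P\|+\|\mathcal K'-2P(1-P)\|\to0\qquad\text{as }k\to\infty.\tag{3.4}
$$
*Under (3.1)–(3.3), for large $\alpha$ and at time $t$,*
$$
\begin{aligned}
\Sigma&=\alpha\,e_1\otimes e_1+O(\alpha^{9/10}),\\
\delta\Sigma&=(\mathcal K\delta a)\,e_1\otimes e_1+O(\alpha^{9/10}),\\
\dot\Sigma&=(\mathcal K\dot a^r)\,e_1\otimes e_1+O(\alpha^{14/5}).
\end{aligned}\tag{3.5}
$$
*If in addition $|\delta\dot a^r|\le C\alpha^{23/8}$ on $I$, then*
$$
\delta\dot\Sigma=\Big(\mathcal K\delta\dot a^r+\frac{\delta a}\alpha\,\mathcal K'\dot a^r\Big)e_1\otimes e_1+O(\alpha^{14/5}).\tag{3.6}
$$

We first study a one-dimensional boundary layer, and then reduce the full problem to it.

### 3.1. Estimates for the boundary layer

For a small function $b$ with compact support in $(-\infty,0]$, consider
$$
d\bar\varrho=(\bar f-1-b)\,dt+\sqrt2\,d\bar W,\qquad\bar f=k/\bar\varrho.
$$
In the distant past, let $\bar\varrho$ have the stationary law $\nu_k\propto\varrho^ke^{-\varrho}d\varrho$. Define $\mathcal S[b]=\mathbb E\bar f(0)$.

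The density with respect to $\nu_k$ solves $\partial_tg=\mathsf Lg-b\,\partial^*g$, where $\mathsf L=-\partial^*\partial$ on $L^2(\nu_k)$. Since $\nu_k$ is log-concave, $\mathsf L$ has a spectral gap, so $\|e^{t\mathsf L}\partial^*\|\le Ct^{-1/2}e^{-ct}$. The Duhamel series therefore converges when $\|b\|_\infty$ is small, with or without compact support. For some $c'>0$ it gives
$$
|D^j\mathcal S[b](b_1,\dots,b_j)|\le C\prod_{i=1}^j\sup_{t\le0}e^{c't}|b_i(t)|,\qquad j\le3.\tag{3.7}
$$

We have $\mathcal S[0]=1$ and $-\partial^*1=\bar f-1=\mathsf L\varrho$. Hence $\mathcal K:=D\mathcal S[0]$ has the kernel $\langle e^{t\mathsf L}\mathsf L\varrho,\mathsf L\varrho\rangle$. In other words,
$$
\mathcal K=\int P_\lambda\,d\varpi(\lambda),
$$
where $\lambda^{-1}d\varpi$ is the spectral measure of $\varrho-\int\varrho\,d\nu_k$ for $-\mathsf L$. The moments of $\nu_k$ give
$$
\int d\varpi=1,\qquad\int\lambda^{-1}d\varpi=\operatorname{Var}\varrho=k+1,\qquad\int\lambda\,d\varpi=\operatorname{Var}\bar f=\frac1{k-1}.
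$$
For constant $b$, scaling gives $D\mathcal S[b]=\int P_{(1+b)^2\lambda}\,d\varpi$. Since $\lambda\partial_\lambda P_\lambda=P_\lambda(1-P_\lambda)$, we obtain
$$
\mathcal K':=D^2\mathcal S[0](1,\cdot)=2\int P_\lambda(1-P_\lambda)\,d\varpi .
$$
Finally, $\|P_\lambda-P_{1/k}\|\le2|\log k\lambda|$ and
$$
\int\log^2(k\lambda)\,d\varpi\le\int\Big(k\lambda+\frac1{k\lambda}-2\Big)d\varpi=\frac1{k-1}+\frac1k.
$$
This proves (3.4).

### 3.2. Reduction to the boundary layer

Here $X\preceq Y$ means $|X|\le C\alpha^{C_0\epsilon}Y$ with $C_0$ absolute. An event is *negligible* if its probability is $O(\alpha^{-N^2})$. By (3.1), $a\le C\alpha^{1+3\epsilon^2}$ on $[-1,t]$.

The pathwise variation $Z=\delta R$ solves
$$
\dot Z=(\tilde A-f)Z-\Gamma YR+\delta\tilde A\,R,\qquad Z(-1)=0,\qquad Y=R\cdot Z,\quad\Gamma=f^2/k.\tag{3.8}
$$
The terms containing $f$ decrease $|Z|$, so $|Z|\le C\alpha^{20N}$ on every path.

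Take $l=\lfloor k/2\rfloor$ in (2.3). Then $\mathcal Gf^l\le-cf^{l+2}+C(1+a)^{l+2}$, so $(\mathbb Ef^l)^{1/l}\preceq\alpha$. Optional stopping shows that $\sup f\le\alpha^{1+\epsilon}$ outside a negligible event. These bounds justify differentiation under the expectations below, and they show that negligible events may be discarded.

By time change and Gaussian tail bounds, we may also assume that each of the finitely many martingales $\mathcal M$ below satisfies
$$
|\mathcal M(t'')-\mathcal M(t')|\le\log\alpha\,\big(|\langle\mathcal M\rangle(t'')-\langle\mathcal M\rangle(t')|^{1/2}+\alpha^{-2}\big)\qquad\text{for all }t',t''.
$$
Define $t_0<t_1<t$ by $\sigma(t_0)=\sqrt{\log\alpha}$ and $\sigma(t_1)=\frac34\log\alpha$. After $t_0$, the rate $a$ exceeds any fixed power of $\log\alpha$.

*Step 1: position of the dumbbell.* We have $d(e^\sigma R_2)=-fe^\sigma R_2\,dt+\sqrt2e^\sigma dW_2$. Integrating from the last zero of $R_2$, or from $-1$ if there is none, gives
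$$
|R_2|\le C(\log\alpha)\,e^{-(1-\epsilon^2)\sigma/2}.\tag{3.9}
$$
Next,
$$
d\varrho=(f|R|^2-2-R\cdot\tilde AR)\,dt-\sqrt2\,R\cdot dW.\tag{3.10}
$$
After $t_0$, the drift is at most $-a/100$ in the zone where $|R|\ge\frac18$ and $\varrho\ge1000k/a$. During an interval $I'$ spent in this zone, the increment of $\varrho$ is therefore at most
$$
-\frac1{200}\int_{I'}a+\frac{C\log^2\alpha}{\min_{I'}a}.
$$
It follows that, after $t_0$, $|R|$ cannot fall from $\frac14$ to $\frac18$, or from $\frac34$ to $\frac12$. Nor can the path stay in the zone while $\sigma$ increases by $200$. Thus, if $t_e$ is the first time in $[t_0,t]$ at which $|R|\ge\frac14$, then
$$
\varrho\le C(\log^2\alpha)\,e^{-(1-\epsilon^2)\sigma}\qquad\text{when }\sigma\ge\sigma(t_e)+200.\tag{3.11}
$$

*Step 2: late dumbbells.* If $|R(t_1)|\le\frac12$, then $|R|\le\frac34$ on $[t_0,t_1]$, and the spring force is bounded there. By Girsanov's theorem we can remove this force, at the price of a density with bounded moments of every order. Without it, $R_1(t_1)$ is Gaussian conditionally on $R(t_0)$ and $W_2$, with variance
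$$
2\int_{t_0}^{t_1}e^{2(\sigma(t_1)-\sigma)}dt'\ge\alpha^{3/2-\epsilon}.
$$
Hölder's inequality gives
$$
\mathbb P\big(|R(t_1)|\le\tfrac12\big)\preceq\alpha^{-3/4}.\tag{3.12}
$$

*Step 3: the variation when $|R(t_1)|\ge\frac14$.* In this case $t_e\le t_1$. On $[-1,t_0]$ the propagator of (3.8) is at most $e^{7N\sigma(t_0)}\preceq1$. The propagator of the triangular matrix $\tilde A$ from $t'$ to $t''$ is at most $Ce^{\sigma(t'')-\sigma(t')}$. On $[t_0,t_e]$, equation (3.8) is a bounded perturbation of this linear system and obeys the same bound. The next $200$ units of $\sigma$ cost a constant factor. By (3.2), up to that time
$$
Z\preceq e^{\sigma}/\alpha\preceq\alpha^{-1/4}.
$$
Afterwards, (3.9) and (3.11) give $\Gamma\gg a$, $|R_2|\ll1$ and $|Z_1|\le2(|Y|+|R_2Z_2|)$. We also have
$$
Z\cdot\tilde AZ\le CaZ_1^2-\tfrac a2Z_2^2,\qquad|Z\cdot\delta\tilde A\,R|\le C|\delta\tilde A|\,(|Z_1|+|R_2Z_2|).
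$$
Consequently
$$
\frac d{dt}|Z|^2\le C|\delta\tilde A|^2\Big(\frac1\Gamma+\frac{R_2^2}a\Big)\preceq\frac{e^{2\sigma}}{\alpha^2}.
$$
The time integral of the right side is $\preceq\alpha^{-1}$. Hence
$$
Z\preceq\alpha^{-1/4}\qquad\text{on }[-1,t].\tag{3.13}
$$

*Step 4: comparison on $I$.* Let $\chi_I$ rise linearly from $0$ to $1$ on the first third of $I$, and equal $1$ afterwards. Put $\bar a=\alpha+\chi_I(a^r-\alpha)$ and $\delta\bar a=\chi_I\delta a^r$. On $I$, solve
$$
d\bar\varrho=(\bar f-\bar a)\,dt+\sqrt2\,d\bar W,\qquad d\bar W=-\frac R{|R|}\cdot dW,
$$
starting from an independent variable with the stationary law for $\bar a=\alpha$. The arguments above give $\alpha^{-1-\epsilon}\le\bar\varrho\le\alpha^{-1+C_0\epsilon^2}$ outside a negligible event. The variation $\bar Y=-\delta\bar\varrho$ solves $\dot{\bar Y}=\delta\bar a-(\bar f^2/k)\bar Y$, so $\bar Y\preceq\alpha^{-1}$ on every path.

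Suppose again that $|R(t_1)|\ge\frac14$. Then $\varrho$ obeys the same bounds as $\bar\varrho$ on $I$, and $R_2\preceq\alpha^{-1/2}$. By (3.10), on the last two thirds of $I$,
$$
d(\varrho-\bar\varrho)=-\frac k{\varrho\bar\varrho}(\varrho-\bar\varrho)\,dt+d\mathcal R,\qquad\sup|\mathcal R|\preceq\alpha^{-3/2}.
$$
The damping rate multiplied by $|I|$ exceeds $\alpha^{\epsilon/2}$. Thus $\varrho-\bar\varrho\preceq\alpha^{-3/2}$ on the last third of $I$.

On $I$ we have $R(t')-R(t)\preceq\alpha^{-1}$. By (3.8) and (3.13), the function $\hat Y(t')=R(t)\cdot Z(t')$ satisfies
$$
\hat Y-Y\preceq\alpha^{-5/4},\qquad\partial_{t'}\hat Y+\Gamma\hat Y-\delta a\preceq\alpha^{3/4}.
$$
Subtracting the equation for $\bar Y$ on the last third of $I$, we obtain $Y(t)-\bar Y(t)\preceq\alpha^{-5/4}$.

*Step 5: moments.* Let $\Theta=f^jQ(R)$, where $j\le3$ and $Q$ is an even polynomial. We claim that at time $t$
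$$
\mathbb E\Theta-Q(e_1)\,\mathbb E\bar f^j\preceq\alpha^{j-1/4},\qquad\delta\mathbb E\Theta-Q(e_1)\,\delta\mathbb E\bar f^j\preceq\alpha^{j-1/4}.\tag{3.14}
$$
The first bound follows from Steps 2 and 4.

For the second, take a smooth cutoff $\chi$ equal to $0$ for $|R|\le\frac14$ and to $1$ for $|R|\ge\frac12$, and evaluate it at $R(t_1)$. We differentiate $\mathbb E[\chi\Theta]$ pathwise, and $\mathbb E[(1-\chi)\Theta]$ by Girsanov's formula:
$$
\begin{aligned}
\delta\mathbb E\Theta={}&\mathbb E\Big[\chi\Big(\tfrac jkf^{j+1}QY+f^j\nabla Q\cdot Z\Big)\Big]+\mathbb E\big[\Theta\,\nabla\chi\cdot Z(t_1)\big]\\
&+\mathbb E\Big[(1-\chi)\,\Theta\,\tfrac1{\sqrt2}\int_{-1}^t\delta\tilde A\,R\cdot dW\Big].
\end{aligned}
$$
By (3.2), each fixed $L^q$ norm of the stochastic integral is $\preceq\alpha^{1/2}$. By (3.12), the last term is therefore $\preceq\alpha^{j+1/2-3/4}$. The terms with $\nabla Q$ and $\nabla\chi$ are $\preceq\alpha^{j-1/4}$ by (3.13). By Steps 2 and 4, the remaining term equals $Q(e_1)\frac jk\mathbb E[\bar f^{j+1}\bar Y]=Q(e_1)\delta\mathbb E\bar f^j$ up to the same error. This proves (3.14).

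*Step 6: conclusion.* By (2.3),
$$
\dot\Sigma=\tfrac1k\,\mathbb E\Big[f^2\big(R\cdot\tilde AR-(1-\tfrac2k)f\big)R\otimes R\Big]+\cdots,
$$
where the omitted terms have degree at most two in $(f,a,h)$, with even polynomials in $R$ as coefficients. In one dimension,
$$
\tfrac d{dt}\mathbb E\bar f=\tfrac1k\,\mathbb E\big[\bar f^2\big(\bar a-(1-\tfrac2k)\bar f\big)\big].
$$
So (3.14) lets us replace $\Sigma$ by $(\mathbb E\bar f)\,e_1\otimes e_1$ in all of (3.5)–(3.6). The errors are $\preceq\alpha^{3/4}$ for $\Sigma$ and $\delta\Sigma$, and $\preceq\alpha^{11/4}$ for their time derivatives.

Rescale time by $\alpha^2$, move $t$ to $0$, and put $b=\bar a/\alpha-1$. By translation invariance, the four one-dimensional quantities become
$$
\mathcal S[b],\qquad D\mathcal S[b]\,\delta b,\qquad D\mathcal S[b]\,\dot b,\qquad D\mathcal S[b]\,\delta\dot b+D^2\mathcal S[b](\delta b,\dot b).
$$
Here $b,\dot b\preceq\alpha^{-1/8}$ and $\delta b\preceq1$. Under the additional assumption, $\delta\dot b$ and $\delta b-\delta b(0)$ are $\preceq\alpha^{-1/8}$ in the weighted norm of (3.7). We now replace the base point $b$ by $0$, and in the last term we replace $\delta b$ by $\delta b(0)$. The errors are $\preceq\alpha^{-1/8}$ in the first two quantities and $\preceq\alpha^{-1/4}$ in the other two. Since $\epsilon$ is small, Proposition 3.1 follows. ∎

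## 4. Dynamics of the layers

In this section we describe the flow at a stagnation point and the way layers change it.

**Initial densities.** To an angle $\theta$ and a traceless matrix $A$ we associate
$$
n=(\cos\theta,\sin\theta),\qquad a=n\cdot An,\qquad h=n\cdot An^\perp+n^\perp\cdot An.\tag{4.1}
$$
Call these values $a_*,h_*$. If $a_*>0$, define on $[-1,0]$
$$
a(t)=\frac{a_*}{1+a_*|t|},\qquad h(t)=-Na(t)+\frac{h_*+Na_*}{(1+a_*|t|)^2}.\tag{4.2}
$$
Solve (2.2) with the corresponding $\tilde A$ and $\psi(-1)=\psi_\infty$, and rotate $\psi(0)$ by $\theta$. For $a_*\ge2$, call the result $\Psi[\theta,A]$. For $a_*\le1$ put $\Psi=\psi_\infty$, and interpolate by a smooth convex combination in between. Then $\Psi$ is a smooth map into $\mathcal L^2$, and its values are probability densities.

**Histories.** Fix $T\le1$. A *history* is a triple
$$
\mathcal H=(\theta_0,A^r,E)\in\mathbb R\times C^1[0,T]\times C[0,T],
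$$
where $A^r$ and $E$ are traceless matrices and $E(0)=0$. It represents the velocity gradient $A=A^r+E$, and $E$ will collect errors. Its stress $\tau$ is that of the solution of (2.2) with datum $\Psi[\theta_0,A(0)]$.

Solve $\dot\theta=n^\perp\cdot An$ with $\theta(0)=\theta_0$. Define $(a,h)$ from $A$, and $(a^r,h^r)$ from $A^r$, by (4.1). Extend both pairs to $[-1,0]$ by (4.2). In the rotating frame $(n,n^\perp)$ the drift matrix is $\tilde A$, so the stress in this frame is the matrix $\Sigma$ of Section 3. Put
$$
s(t)=\int_t^Ta,\qquad K=-\frac h{Na},\qquad\mathsf a=\dot a^r,\qquad\mathsf h=\frac{\dot h^r}N,\qquad\mathsf s=\dot\Sigma_{11},
$$
$$
g=\max\{|\mathsf a|,\ |\mathsf h|,\ |\mathsf a+\mathsf h|,\ 20|\mathsf s|\},\qquad\Upsilon(s)=\exp\big(\Lambda(1-e^{-s/2})\big).
$$
A history is *admissible* if on $[0,T]$
$$
|E|<1,\quad a>\frac{a_0}2,\quad\frac12<K<5,\quad|\log a-\sigma|<\epsilon^2\sigma,\quad g<\Upsilon(s)\,a^{23/8}.\tag{4.3}
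$$
Admissible histories form an open set. They satisfy (3.1) and the conditions on $a^r$ in (3.3).

**Layers.** For $M_T\in[\frac12,12]$, solve
$$
\dot m=2am+h,\qquad m(T)=NM_T.
$$
The line spanned by $\mathbf e=mn+n^\perp$ is then transported by the flow $\dot y=Ay$. The function $M=m/N$ satisfies $\partial_sM=K-2M$, so it stays in $[\frac14,12]$.

A *layer* is a variation $\delta\mathcal H=(q_0,\ \beta(t)\,\mathbf e\otimes\mathbf e^\perp,\ 0)$ such that
$$
\mu|\mathbf e|^4\beta+\mathbf e\cdot\delta\tau\,\mathbf e^\perp=0\qquad\text{on }[0,T].\tag{4.4}
$$
This is the Stokes equation for a plane wave with wave vector parallel to $\mathbf e^\perp$. We write $q=\delta\theta$ and $w=mq$, and we normalize by $w(T)=1$. Lemma 4.2 shows that there is exactly one such layer for each $M_T$. We shall use the functions
$$
\gamma=\mu\Big(m+\frac1m\Big)^2,\qquad\Xi=M\,\frac{(1+m^{-2})^2}{1+\gamma},\qquad G=\frac{1-m^{-2}}{1+\gamma}-\frac{K\,\Xi}{N^2}.
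$$
The quantities $\gamma$, $\Xi-M$ and $G-1$ are $o(1)$, and so are their derivatives in $M$.

**Two families.** Let $\pi_1$ and $\pi_{11}$ be smooth probability densities supported within distance $s_0$ of $1$ and of $11$. Put $\pi=(1+c_\pi)\pi_1-c_\pi\pi_{11}$, where $c_\pi$ is determined by
$$
\int\Xi(M_T)\,\pi(M_T)\,dM_T=0.\tag{4.5}
$$
For small $s_0$ and large $N$, $c_\pi$ is as close to $\frac1{10}$ as we wish. Brackets $\langle\cdot\rangle$ now denote integration against $\pi(M_T)dM_T$. We define
$$
V(\mathcal H)=\langle\delta\mathcal H\rangle,\qquad\bar w=\langle w\rangle.
$$

We shall follow the vector field $V$ approximately. Consider a continuous, piecewise affine path $\zeta\mapsto\mathcal H$ of admissible histories, defined on an interval that starts at $\zeta=0$. We call it *accurate* if, on each affine piece,
$$
\|\partial_\zeta\mathcal H-V(\mathcal H)\|\le\tfrac14e^{-\zeta},\qquad|\partial_\zeta X-\langle\delta X\rangle|\le\bar w\quad\text{on }[0,T]\quad\text{for }X=a,h,\mathsf a,\mathsf h,\mathsf s.\tag{4.6}
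$$
We assume that at $\zeta=0$
$$
|E|\le\tfrac12,\quad|A|\le Ca_0,\quad a=(1+o(1))a_0,\quad K=1+o(1),\quad s\le1,\quad g=O(a^{14/5}).\tag{4.7}
$$

**Proposition 4.1.** *Along an accurate path, $a(t)$ increases with $\zeta$, and*
$$
|E|\le\tfrac34,\qquad0.9\le K\le4.9,\qquad|\log a-\sigma|\le\tfrac12\epsilon^2\sigma,\qquad g\le\tfrac12\Upsilon a^{23/8}.\tag{4.8}
$$
*Moreover $|A|\le Ca$, and $\|V(\mathcal H)\|$ is bounded for bounded $\zeta$. If the path is defined for all $\zeta\ge0$, then for each $t<T$*
$$
\lim_{\zeta\to\infty}a(t)\asymp\frac1{T-t},\qquad s(t)\ge\frac\zeta2-C_t,\qquad\int_0^\infty a(t)\,e^{-s(t)/2}\,d\zeta\le\frac C{T-t}.\tag{4.9}
$$

### 4.1. Estimates for one layer

**Lemma 4.2.** *For admissible $\mathcal H$, the normalized layer exists, is unique, and depends smoothly on $(\mathcal H,M_T)$. It satisfies $w>0$, $|\beta|\le Caw$, $|\dot\beta|\le Ca^3w$, and*
$$
\delta a=\dot w=\big(G+O(a^{-1/10})\big)aw,\qquad\delta K=\Big(\big(1+4\mu+N^{-2}K^2\big)\Xi+O(a^{-1/10})\Big)w.\tag{4.10}
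$$
*At each time $t$, with $P_*=P_{(1+\gamma)a^2/(k\gamma)}$ and up to errors $o(1)a^{23/8}w$,*
$$
\delta\mathsf a=w\Big(\frac{(1-P_*)\mathsf h}M+P_*(2\mathsf s-\mathsf a)\Big),\qquad\delta\mathsf h=w\,P_*(\mathsf h+M\mathsf a-2M\mathsf s),\qquad\delta\mathsf s=w\,\mathsf s.\tag{4.11}
$$
*Here the coefficients $a,\gamma,M,w$ are evaluated at $t$.*

*Proof.* In the frame $(n,n^\perp)$ we have $\mathbf e=(m,1)$ and $\mathbf e^\perp=(-1,m)$. Varying the equation for $\theta$ and the definitions (4.1) gives
$$
\dot q=-\beta-2aq,\qquad\delta a=hq-m\beta,\qquad\delta h=(m^2-1)\beta-4aq.\tag{4.12}
$$
The last two identities also hold with $(a^r,h^r)$ in place of $(a,h)$. Together with the equation for $m$, (4.12) gives $\dot w=\delta a$. Equation (4.4) becomes
$$
\gamma m\beta+m^{-1}\,\mathbf e\cdot\big(\delta\Sigma+q(J\Sigma-\Sigma J)\big)\mathbf e^\perp=0.\tag{4.13}
$$
When $\Sigma$ and $\delta\Sigma$ are multiples of $e_1\otimes e_1$, the second term equals $-\delta\Sigma_{11}+(1-m^{-2})w\Sigma_{11}$.

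*Existence.* On $[-1,0]$ we have $e^{\sigma-\sigma(0)}=(1+a_*|t|)^{-1}$. By (4.2),
$$
|\delta a|+|\delta h|\le Ca\,e^{\sigma-\sigma(0)}\Big(|w(0)|+\frac{|\delta a(0)|}{a(0)}\Big)\qquad\text{on }[-1,0].
$$
So Proposition 3.1 applies at $t=0$, and there (4.13) reads
$$
\big(1+\gamma+O(a^{-1/10})\big)\delta a=\big((1+\gamma)G+O(a^{-1/10})\big)aw.
$$
This determines $\beta(0)$ from $q_0$. By Lemma 2.1, (4.4) is then a linear Volterra equation for $\beta$ with an integrable kernel. It has a unique continuous solution, which is $C^1$ because $\delta\tau$ is. The linear problem depends smoothly on $(\mathcal H,M_T)$, and so does its solution. We take $q_0>0$ and normalize at the end.

*Proof of (4.10).* Suppose that $w>0$ and $|\delta a-aw|\le\epsilon aw$ on $[0,t]$. This is true for small $t$. Then the variation divided by $w(t)$ satisfies (3.2) and (3.3), and the same holds at all earlier times. From (3.5) and (4.13),
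$$
(\gamma+\mathcal K)\delta a=(1+\gamma)Gaw+O(a^{9/10}w).\tag{4.14}
$$
On the window $I$ that ends at $t$, the functions $a,h,m,w$ and the kernels are constant up to relative errors $O(a^{-1/8+\epsilon})$. So (4.14) holds on the right half of $I$ with coefficients frozen at $t$. If $I$ contains negative times, it holds there too, because $\delta a=\delta a(0)(1+O(a^{-1+\epsilon}))$ at those times.

The Laplace transform gives
$$
(\gamma+P)^{-1}P=\frac{P_*}{1+\gamma},\qquad\gamma(\gamma+P)^{-1}=1-\frac{P_*}{1+\gamma}.\tag{4.15}
$$
By (3.4), for large $k$ a Neumann series inverts $\gamma+\mathcal K$. The series also converges with a small exponential weight. The inverse therefore has an exponential tail on the time scale $a^{-2}$, and the left half of $I$ contributes a negligible amount.

Inverting (4.14) yields the first formula in (4.10). It improves the assumed bound, so it holds on all of $[0,T]$. For the second formula, substitute it into
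$$
\delta h=(1-m^{-2})(hw-m\,\delta a)-\frac{4aw}m,\qquad\delta K=-\frac{\delta h}{Na}-\frac{K\,\delta a}a,
$$
and use $4+(m-1/m)^2=\gamma/\mu$.

*Proof of (4.11).* Let $L=1+\max_{[0,T]}|\delta\mathsf a|/(a^{23/8}w)$, which is finite. Differentiate (4.12) and (4.13) in time. The terms containing $\dot m$ or $\dot q$ are $O(a^2w)$. Apply Proposition 3.1 to the variation divided by $Lw(t)$. We get $\mathsf s=\mathcal K\mathsf a+O(a^{14/5})$ and, up to errors $O(La^{14/5}w)$,
$$
\begin{gathered}
m\dot\beta=\frac{w\mathsf h}M-\delta\mathsf a,\qquad\delta\mathsf h=(1-m^{-2})(w\mathsf h-M\delta\mathsf a),\\
\delta\mathsf s=(1-m^{-2})w\mathsf s+\gamma m\dot\beta=\mathcal K\delta\mathsf a+Gw\,\mathcal K'\mathsf a .
\end{gathered}\tag{4.16}
$$
Hence
$$
(\gamma+\mathcal K)\delta\mathsf a=w\Big(\frac{\gamma\mathsf h}M+(1-m^{-2})\mathcal K\mathsf a-G\mathcal K'\mathsf a\Big)+O(La^{14/5}w).
$$
At negative times in $I$ every term is $O(a^2w)$, so this relation holds there as well. We freeze the coefficients and invert as before. This gives $L\le C+CLa_0^{-3/40}$, so $L\le C$.

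By (3.4) we may now replace $\mathcal K$ by $P$, and $\mathcal K'\mathsf a$ by $2P(\mathsf a-\mathsf s)$. Then (4.15) gives the formula for $\delta\mathsf a$. The other two formulas and the bound on $\dot\beta$ follow from (4.16). ∎

### 4.2. Estimates for the two families

The functions $M$ of two layers differ by at most $12e^{-2s}$. Also $\int_0^Ta^{-1/10}\,a\,dt=o(1)$ by (4.3). Therefore (4.10) gives
$$
w=(1+o(1))\bar w,\qquad\langle\delta a\rangle=\dot{\bar w}=(1+o(1))\,a\bar w,\qquad\bar w=e^{-(1+o(1))s}.\tag{4.17}
$$
By (4.5), $\langle M_T\rangle=o(1)$. Hence
$$
\frac{\langle w\,\Xi\rangle}{\bar w}-\int_0^se^{-2(s-s')}K\,ds'
$$
is $o(1)$, and so is its derivative in $s$. It vanishes at $s=0$, again by (4.5). Since $0<K<5$, it follows that
$$
-o(1)(1-e^{-2s})-Ca^{-1/10}\le\frac{\langle\delta K\rangle}{\bar w}\le\Big(\frac52+o(1)\Big)(1-e^{-2s})+Ca^{-1/10}.\tag{4.18}
$$
Condition (4.5) also shows that $c_*=\langle G(M_T,K)\rangle$ does not depend on $K$. Thus
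$$
\langle\delta a\rangle/a=c_*+O(s+a^{-1/10})\qquad\text{for }s\le1.\tag{4.19}
$$

*Proof of Proposition 4.1.* We fix $t$ and integrate in $\zeta$. By (4.6) and (4.17),
$$
\partial_\zeta\log a=(1+o(1))\bar w,\qquad\partial_\zeta s=(1+o(1))(1-\bar w),\qquad\partial_\zeta\sigma=(1+o(1))\bar w.\tag{4.20}
$$
For the last identity we used $\sigma(t)=\log(1+a(0))+\int_0^ta$. So $a$ increases, $a\le Ca_0e^{2\zeta}$, and the bound on $\log a-\sigma$ in (4.8) holds. The bounds on $E$, $A$ and $V$ follow from (4.6) and Lemma 4.2.

*The shear.* By (4.20), $\int a^{-1/10}\bar w\,d\zeta=O(a_0^{-1/10})$. In the other terms of (4.18) we use $s$ as the variable of integration. These terms vanish if $t=T$. We obtain
$$
1-o(1)\le K\le1+\frac52\int_0^\infty\frac{e^{-s}(1-e^{-2s})}{1-e^{-s}}\,ds+o(1)=\frac{19}4+o(1).
$$

*The time derivatives.* Suppose that $g/(\Upsilon a^{23/8})$ reaches $\frac12$ for the first time at some point $(\zeta,t)$. The denominator is constant on $I$ up to a factor $1+o(1)$, and $g=O(a^{14/5})$ at negative times in $I$. So $\sup_Ig\le(1+o(1))g(t)$. Let $X$ be one of the four quantities that define $g$, chosen so that $|X|=g$ at this point. We show that $|X|/(\Upsilon a^{23/8})$ has a negative left derivative in $\zeta$ there, which is a contradiction.

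Suppose first that $s\le s_0$. Then $w$ is close to $1$, and $M$ is close to $1$ or to $11$. The operator $P_*$ has norm one. For $w=1$, (4.11) therefore gives the following bounds, in units of $\sup_Ig$.

| | $\delta\mathsf a$ | $\delta\mathsf h$ | $\delta\mathsf a+\delta\mathsf h$ | $20\,\delta\mathsf s$ |
|---|---|---|---|---|
| $M=1$ | 2.1 | 1.1 | 1 | 1 |
| $M=11$ | 1.3 | 12.1 | 13.4 | 1 |
| sum with weights 1.1 and 0.1 | 2.44 | 2.42 | 2.44 | 1.2 |

In the first row we used $\delta\mathsf a=\mathsf h-P_*(\mathsf a+\mathsf h-2\mathsf s)$ and $\delta\mathsf h=P_*(\mathsf a+\mathsf h-2\mathsf s)$. For small $s_0$ we get $\partial_\zeta\log|X|\le2.5$. On the other hand, $\partial_\zeta\log(\Upsilon a^{23/8})\ge2.8$ by (4.20).

Now suppose that $s\ge s_0$. Then (4.11) gives $\partial_\zeta\log|X|\le C_*\bar w$, where $C_*$ is absolute and independent of $\Lambda$. For large $\Lambda$,
$$
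\partial_\zeta\log\Upsilon=\tfrac\Lambda2e^{-s/2}\,\partial_\zeta s>C_*\bar w.
$$
This completes the proof of (4.8).

*The rate.* Let $t<T$. By (4.20), $s(t)$ reaches $1$ at a finite value $\zeta_t$, and afterwards $\partial_\zeta s(t)\ge\frac12$. For $\zeta\le\zeta_t$, (4.19) applies at every $t'\in[t,T]$, and its error term has a bounded integral in $\zeta$ by (4.20). Hence $a(t')\asymp a(t)$ for these $t'$. At $\zeta_t$ this gives $(T-t)a(t)\asymp s(t)=1$.

After $\zeta_t$, $\log a(t)$ increases by at most $C\int_1^\infty e^{-s/2}ds$. This proves the first two statements in (4.9). The third follows by splitting the integral at $\zeta_t$, since $\partial_\zeta a\ge a/4$ before $\zeta_t$. ∎

## 5. Finite-time blow-up

Let $\mathscr S$ be the set of smooth solutions of (1.1) on $[0,T]$ with data of the form
$$
\big(u_0,\ \Psi[\vartheta,\nabla u_0]\big),
$$
where $u_0$ is an odd divergence-free Schwartz field and $\vartheta$ is an even Schwartz function. By uniqueness, $u$ stays odd and $\psi$ stays even in $x$. So $u(t,0)=0$, and $\psi(t,0,\cdot)$ solves (2.2) with $A=\nabla u(\cdot,0)$. We say that the solution *carries* a history if $\theta_0=\vartheta(0)$ and $A^r+E=\nabla u(\cdot,0)$.

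Given an admissible history, let $F(t)$ be the propagator of $\dot y=Ay$ from $t$ to $T$. As in Step 3 of Section 3.2, $|F(t)|\le Ce^{s(t)}$. Fix a smooth probability density $\omega$ supported in $(1,2)$. We superpose the layers by setting
$$
(\nabla v^1,\varphi^1)(t,y)=\Big\langle\int(\delta A,\delta\psi)(t)\,\cos\big(\lambda\,\mathbf e^\perp(T)\cdot F(t)y\big)\,\omega(\lambda)\,d\lambda\Big\rangle,\tag{5.1}
$$
with $v^1$ odd. Define $\vartheta^1(y)$ by the same formula at $t=0$, with amplitude $q_0$.

The wave vector $\lambda F(t)^{\mathsf T}\mathbf e^\perp(T)$ is parallel to $\mathbf e^\perp(t)$. Hence $v^1$ is well defined and divergence free. The map $(\lambda,M_T)\mapsto\lambda\mathbf e^\perp(T)$ is a diffeomorphism onto its image, with Jacobian of modulus $\lambda N$. So $v^1,\varphi^1,\vartheta^1$ are Schwartz functions of $y$, with seminorms that are locally bounded in $\mathcal H$. Plancherel's theorem and (2.1) give
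$$
\|\nabla v^1(t)\|_{\dot B}+\|\varphi^1(t)\|_{\dot B}\le Ce^{2s(t)/p}\sup_{M_T}\big(|\delta A(t)|+\|\delta\psi(t)\|_{\mathcal L^2}\big).\tag{5.2}
$$

The next proposition inserts this wave packet into an exact solution. Its constant depends only on the history, and not on the rest of the solution.

**Proposition 5.1.** *There is a locally bounded function $C_{\mathcal H}\ge1$ on the set of admissible histories with the following property. Let $(u,\psi)\in\mathscr S$ carry $\mathcal H$, and let $0<\kappa\le1/C_{\mathcal H}$. For all sufficiently small $\ell>0$, the data*
$$
u_0'=u_0+\kappa\ell\,v^1(0,\cdot/\ell),\qquad\vartheta'=\vartheta+\kappa\,\vartheta^1(\cdot/\ell)
$$
*define a solution $(u',\psi')\in\mathscr S$. On $[0,T]$ it satisfies*
$$
\big\|\nabla(u'-u)-\kappa(\nabla v^1)(t,\cdot/\ell)\big\|_{\dot B\cap L^\infty}+\big\|\psi'-\psi-\kappa\varphi^1(t,\cdot/\ell)\big\|_{\dot B}\le C_{\mathcal H}\kappa^2.\tag{5.3}
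$$
*Moreover, $(u'-u,\psi'-\psi)\to0$ in $C([0,T];L^2)$ as $\ell\to0$.*

*Proof.* Write $y=x/\ell$, $u'=u+\ell v$ and $\psi'=\psi+\varphi$. With $u^\ell(y)=u(\ell y)/\ell$ and $\psi^\ell(y)=\psi(\ell y)$, the equations are $\operatorname{div}v=0$ and
$$
\begin{aligned}
&\ell^2\big(\partial_tv+(u^\ell+v)\cdot\nabla v+v\cdot\nabla u^\ell\big)-\mu\Delta v+\nabla\Pi=\operatorname{div}\tau[\varphi],\\
&\partial_t\varphi+(u^\ell+v)\cdot\nabla\varphi+v\cdot\nabla\psi^\ell=\mathcal L\varphi-\operatorname{div}_R\big(\nabla u^\ell R\varphi+\nabla v\,R(\psi^\ell+\varphi)\big).
\end{aligned}\tag{5.4}
$$
As $\ell\to0$, we have $u^\ell\to Ay$ and $\psi^\ell\to\psi(t,0)$ locally uniformly, with all derivatives in $y$.

*Step 1: the limit problem.* Set $\ell=0$ in (5.4), using these limits, and take the datum
$$
\varphi^0(0)=\Psi[\theta_0+\kappa\vartheta^1,\ A(0)+\kappa\nabla v^1(0)]-\Psi[\theta_0,A(0)]=\kappa\varphi^1(0)+O(\kappa^2).
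$$
This problem depends only on $\mathcal H$ and $\kappa$. Its first equation expresses $\nabla v$ through Riesz transforms of $\tau[\varphi]$.

Let $\mathcal Y^j$ be the space with norm $\|\langle y\rangle^{1/2}\varphi\|_{H^j}$, where $\langle y\rangle=(1+|y|^2)^{1/2}$. Riesz transforms are bounded on it, since $\langle y\rangle$ is an $A_2$ weight. Also $\mathcal Y^0\subset L^{3/2}$, so the odd field $v$ is controlled in $L^6\cap L^\infty$. Using Lemma 2.1 to absorb the terms with $\operatorname{div}_R$, we obtain the energy estimate
$$
\frac d{dt}\|\varphi\|^2_{\mathcal Y^6}\le C_{\mathcal H}\big(1+\|\varphi\|^2_{\mathcal Y^6}\big)\|\varphi\|^2_{\mathcal Y^6}.
$$
For small $\kappa$, the usual regularization gives a solution $(v^0,\varphi^0)$ on $[0,T]$ with $\|\varphi^0\|_{\mathcal Y^6}\le C_{\mathcal H}\kappa$.

By (4.4), $(v^1,\varphi^1)$ solves the linearization of this problem at zero. The same estimate for the difference gives
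$$
\|\varphi^0-\kappa\varphi^1\|_{\mathcal Y^5}+\|\nabla(v^0-\kappa v^1)\|_{\mathcal Y^5}\le C_{\mathcal H}\kappa^2.\tag{5.5}
$$

*Step 2: an approximate solution.* Let $\eta>0$. From now on, $C$ may depend on $(u,\psi)$, but not on $\eta$ or $\ell$.

Since $v^0\in L^6$, its stream function is $O(|y|^{2/3})$. Multiply the stream function and $\varphi^0$ by a radial cutoff of large radius, and mollify the stream function in $(t,y)$. This produces a pair $(\bar v,\bar\varphi)$ with compact support in $y$. The field $\bar v$ is smooth, odd and divergence free, and
$$
\|\nabla(\bar v-v^0)\|_{H^4}+\|\bar v-v^0\|_{L^\infty}+\|\bar\varphi-\varphi^0\|_{\mathcal Y^4}\le\eta.
$$
For small $\ell$, this pair solves (5.4) with errors $\operatorname{div}F_1$ and $F_2+\operatorname{div}_RF_3$, where $\sup_t\|F_i\|_{H^3}\le C\eta$. Indeed, the coefficients converge on its support. The inertial term is $\ell^2$ times the divergence of a field that is bounded in $H^3$. The vector field $Ay\cdot\nabla$ applied to the cutoff is bounded independently of the radius.

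*Step 3: stability.* Let $(\tilde v,\tilde\varphi)=(v-\bar v,\varphi-\bar\varphi)$ and
$$
\mathcal E=\ell^2\|\tilde v\|^2_{H^3}+\|\tilde\varphi\|_{H^3}^2 .
$$
For small $\ell$ we have $\mathcal E(0)\le C\eta^2$. Two terms in the equation for $\tilde\varphi$ require control of $\tilde v$ itself. They satisfy
$$
\|\tilde v\cdot\nabla\psi^\ell\|_{H^3}\le C\ell\|\tilde v\|_{H^3},\qquad\|\tilde v\cdot\nabla\bar\varphi\|_{H^3}\le C\|\nabla\tilde v\|_{H^3}\|\bar\varphi\|_{\mathcal Y^4}.
$$
For the second bound we used $\tilde v(t,0)=0$ and Morrey's inequality $|\tilde v|\le C|y|^{1/2}\|\nabla\tilde v\|_{L^4}$. The other terms are estimated by the usual product and commutator bounds, and by Lemma 2.1. As long as $\mathcal E\le1$,
$$
\ell^2\frac d{dt}\|\tilde v\|_{H^3}^2+\mu\|\nabla\tilde v\|_{H^3}^2\le C(\mathcal E+\eta^2),\qquad\frac d{dt}\|\tilde\varphi\|_{H^3}^2\le C\big(\|\nabla\tilde v\|_{H^3}^2+\mathcal E+\eta^2\big).
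$$
Add a large multiple of the first inequality to the second. Gronwall's lemma gives $\mathcal E\le C\eta^2$. For small $\eta$, the smooth solution therefore exists on $[0,T]$. The convergence in $L^2$ follows by undoing the scaling.

*Step 4: the velocity gradient.* With $\mathbb P$ the Leray projector,
$$
\ell^2\partial_t\tilde v-\mu\Delta\tilde v=\mathbb P\operatorname{div}\tilde F .
$$
Since $\ell u^\ell$ is bounded in $W^{2,\infty}$, Step 3 gives $\sup_t\|\tilde F\|_{H^2}\le C\eta$. Duhamel's formula on each dyadic block yields
$$
\|\nabla\tilde v(t)\|_{\dot B^1_{2,1}}\le\|\nabla\tilde v(0)\|_{\dot B^1_{2,1}}+C\sum_{j\in\mathbb Z}2^j\sup_t\|\dot\Delta_j\tilde F\|_{L^2}\le C_{\mathcal H}\kappa^2+C\eta .
$$
We choose $\eta$ with $C\eta\le\kappa^2$. Together with (5.5), this proves (5.3). ∎

*Proof of Theorem 1.2.* Take an odd divergence-free field $u_{\rm in}\in C_c^\infty$ with
$$
\nabla u_{\rm in}(0)=a_0\begin{pmatrix}1&-N\\0&-1\end{pmatrix},
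$$
and take $\vartheta=0$. Let $(u_1,\psi_1)$ be the local smooth solution. Put $A^r\equiv\nabla u_{\rm in}(0)$ and $E=\nabla u_1(\cdot,0)-A^r$. For sufficiently small $T>0$, this history $\mathcal H_1$ satisfies (4.7). The bound on $g$ follows from $|\dot\theta|\le1$ and (3.5). In particular $\mathcal H_1$ is admissible. We fix this $T$ and put $\zeta_1=0$.

*The induction.* Suppose that $(u_j,\psi_j)\in\mathscr S$ carries the endpoint $\mathcal H_j$ of an accurate path on $[0,\zeta_j]$. The solution given by Proposition 5.1 carries a history $\mathcal H'$ with
$$
\|\mathcal H'-\mathcal H_j-\kappa V(\mathcal H_j)\|\le C_{\mathcal H_j}\kappa^2.\tag{5.6}
$$
To define $\mathcal H'$, add $\kappa V(\mathcal H_j)$ to $\mathcal H_j$, and add to $E$ the error in (5.3) at $x=0$. This error vanishes at $t=0$.

Let $\kappa_j$ be the largest dyadic number $\kappa\le e^{-\zeta_j}/C_{\mathcal H_j}$ with the following property: for every $\mathcal H'$ satisfying (5.6), the segment from $\mathcal H_j$ to $\mathcal H'$ extends the path accurately to $[0,\zeta_j+\kappa]$. The admissible set is open, $V$ is continuous, $\bar w$ is positive, and the quantities in (4.6) are $C^1$ functions of the history. So $\kappa_j$ exists, and it is locally bounded below as a function of $(\mathcal H_j,\zeta_j)$.

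Apply Proposition 5.1 with $\kappa=\kappa_j$ to define $(u_{j+1},\psi_{j+1})$ and $\mathcal H_{j+1}$, and put $\zeta_{j+1}=\zeta_j+\kappa_j$. We take $\ell$ so small that two further conditions hold. The solution changes by at most $2^{-j}$ in $C([0,T];L^2)$. The Schwartz functions added to the data have $C^j$ norm at most $2^{-j}$ on $\{|x|\ge2^{-j}\}$.

We claim that $\zeta_j\to\infty$. Otherwise, by Proposition 4.1, $\mathcal H_j$ converges to a history that satisfies (4.8) and $a\ge\frac34a_0$. This limit is admissible. Then $\kappa_j$ is bounded below, which is a contradiction. So the path is defined for all $\zeta$, and (4.9) holds.

*Convergence.* Fix $T'<T$, and write $a_j,s_j,\bar w_j$ for the quantities of $\mathcal H_j$. By Proposition 4.1, the matrices $A$ are bounded on $[0,T']$, uniformly in $j$. Since $w$ increases in time, Lemma 4.2 and the variation of (2.2) give
$$
|\delta A(t)|+\|\delta\psi(t)\|_{\mathcal L^2}\le C_{T'}\,\bar w_j(t)\qquad\text{for }t\le T'.
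$$
By (5.2), (5.3) and (4.17), for $t\le T'$,
$$
\|\nabla(u_{j+1}-u_j)(t)\|_{\dot B}+\|(\psi_{j+1}-\psi_j)(t)\|_{\dot B}\le C_{T'}\,\kappa_j\,e^{-(1-2/p-o(1))s_j(t)}+\kappa_je^{-\zeta_j}.
$$
We have $p>2$ and $s_j(t)\ge s_j(T')\ge\zeta_j/2-C_{T'}$, so the right side is summable, uniformly in $t\le T'$. Hence $(u_j,\psi_j)$ converges in $C([0,T'];\mathcal X_p)$ for every $T'<T$. The limit $(u,\psi)$ solves (1.1).

The angles $\vartheta_j$ converge uniformly by the same bound. Their limit $\vartheta$ and the limit velocity $u_0$ are smooth away from the origin. We have $\psi_0=\Psi[\vartheta,\nabla u_0]$ and $\nabla u_0\to0$ at infinity, so $\psi_0=\psi_\infty$ for large $|x|$. This proves part 1.

*Blow-up.* By (3.5), $|\tau[\psi_j](t,0)|\asymp a_j(t)$. Also $|\nabla u_j(t,0)|\ge a_j(t)$. Letting $j\to\infty$ and using (4.9), we obtain the bounds on $\tau(t,0)$ and the lower bound on $\nabla u(t,0)$. By (5.1), (5.3) and (4.9),
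$$
\|\nabla u(t)\|_{L^\infty}\le C+C\sum_j\kappa_j\,a_j(t)\,e^{-s_j(t)/2}\le C+C\int_0^\infty a(t)\,e^{-s(t)/2}\,d\zeta\le\frac C{T-t}.
$$
This proves part 2. Finally, $\int_0^T|\tau[\psi_j](t,0)|\,dt\ge c\,s_j(0)\to\infty$, which is part 3. ∎
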